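# The number of facets in a triangulation of $\mathbb{CP}^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the least number of facets in a triangulation of $\mathbb{CP}^n$ is $n^{n/2+o(n)}$. For $\mathbb{RP}^d$ we prove that it lies between $(cd)^{d/4}$ and $(Cd)^{d/4}$, where $c,C>0$ are absolute constants. The earlier lower bounds were exponential in the dimension. Our lower bound comes from Morse theory on a space of probability measures, and it also applies to quaternionic projective spaces, closed symplectic manifolds and essential manifolds. For the upper bounds we decompose projective space into a small number of polytopes, each an iterated join and product, and triangulate these at random.

## 1 Introduction

How small can a triangulation of the complex projective space $\mathbb{CP}^n$ be? This old question of combinatorial topology has two standard versions, in which one counts either vertices or facets. For a closed manifold $M$, let $F(M)$ denote the least number of facets of a simplicial complex homeomorphic to $M$.

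Explicit triangulations of $\mathbb{CP}^n$ for all $n$ were found by Datta and Spreer [6]. They divide a staircase subdivision of $(\mathbb S^2)^n$ by the symmetric group, and obtain a simplicial cell decomposition with $(2n)!/n!=n^{n+o(n)}$ facets. In such a decomposition, distinct simplices may have the same vertices. Its derived subdivision is a simplicial complex with $n^{3n+o(n)}$ facets.

For vertices, Arnoux and Marin [2] gave quadratic lower bounds, and Adiprasito, Avvakumov and Karasev [1] found the first triangulations of $\mathbb{RP}^d$ with subexponentially many vertices. Recently Frick, Hosseini, Myzelev, Narnapatti and Vasileuski [8] showed that the least number of vertices is $\exp(\Theta(\sqrt d))$ for $\mathbb{RP}^d$ and $\exp(\Omega(\sqrt n))$ for $\mathbb{CP}^n$.

Less is known about facets. A theorem of Bárány and Lovász [4] gives $F(\mathbb{RP}^d)\ge 2^d$, and Avvakumov and Karasev [3] proved $F(\mathbb{CP}^n)\ge 2^n$. Both bounds hold for simplicial cell complexes as well. In that class $2^d$ is attained, by the antipodal quotient of the boundary of a cross polytope. As far as we know, no superexponential lower bound was available for triangulations of either family.

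In this article we determine the growth of both functions. We prove that, for large $n$ and $d$,
$$
(cn)^{n/2}\le F(\mathbb{CP}^n)\le n^{n/2}(\log n)^{Cn},\qquad (cd)^{d/4}\le F(\mathbb{RP}^d)\le (Cd)^{d/4}
$$
(cf. Theorems 6.1 and 6.2). Thus $\mathbb{CP}^n$ has a genuine triangulation whose size is roughly the square root of that of the cell decomposition in [6], and this exponent is optimal. The lower bound holds for every complex that has a non-zero top-dimensional cup product of classes of bounded degree (cf. Theorem 3.3).

The lower bound builds on the method of [8], where entropy, a logarithmic barrier and a trace estimate are used to bound Morse indices, and maps to Postnikov sections are compressed to dimension $O(\log^2 f_0)$, with $f_0$ the number of vertices. To count facets, we work with measures on the lattice points of the complex, and we make a bound on their covariance an extra variable of the Morse function. The logarithmic term in this variable is suggested by Rissanen's bound in universal coding [12].

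For the upper bounds, we split the coordinates into about $\sqrt n$ blocks, as in [1]. This leads to a decomposition of $\mathbb{CP}^n$ into $(\log n)^{O(n)}$ polytopes (cf. Theorem 5.4). We triangulate them using random heights instead of staircases (cf. Theorem 4.3).

## 2 Preliminaries

All simplicial complexes are finite, and a *facet* is a maximal face. For a finite set $V$, let $\Delta(V)\subset\mathbb R^V$ be the simplex of probability vectors. A simplicial complex $K$ with vertex set $V$ has geometric carrier $|K|\subseteq\Delta(V)$. For symmetric matrices, $A\preceq B$ means that $B-A$ is positive semidefinite.

Our *polytopal complexes* are families of non-empty faces of a polytope that are closed under passing to non-empty faces. A regular CW complex is homeomorphic to the order complex of its poset of cells [5]. Hence a regular CW complex and a polytopal complex with opposite posets are homeomorphic.

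Generic heights on the vertices of a polytope induce a triangulation, namely the projection of the upper faces of the lifted polytope. Its restriction to a face is the triangulation induced on that face [7]. So generic heights on the vertices of a polytopal complex subdivide it into a simplicial complex without new vertices.

**Definition 2.1.** Let $s\ge1$. An *$s$-type* is a connected CW complex $Y$ with $\pi_j(Y)=0$ for all $j>s$. A $d$-dimensional simplicial complex $K$ is *$s$-essential* if some map from $|K|$ to an $s$-type does not factor, up to homotopy, through a CW complex of dimension less than $d$.

**Example 2.2.** Suppose that classes $\alpha_i\in H^{s_i}(K;R)$, with $1\le s_i\le s$, have a non-zero product in $H^d(K;R)$. The corresponding map to $\prod_i K(R,s_i)$ shows that $K$ is $s$-essential. Thus triangulations of $\mathbb{RP}^d$ are $1$-essential, those of $\mathbb{CP}^n$ and of all closed symplectic manifolds are $2$-essential, and those of $\mathbb{HP}^n$ are $4$-essential. Triangulations of a closed manifold $M$ that is essential in Gromov's sense are $1$-essential, with $Y=K(\pi_1M,1)$.

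## 3 A lower bound for essential complexes

In this section we show that a complex with few facets can be deformed to lower dimension through probability vectors that almost lie on the complex.

Let $K$ be a simplicial complex with vertex set $V$, and let $r\ge2$. For $x\in\Delta(V)$ put
$$
U_r(x)=\sum_{\substack{(v_1,\dots,v_r)\in V^r\\ \{v_1,\dots,v_r\}\notin K}}x_{v_1}\cdots x_{v_r}.
$$
This is the probability that $r$ independent samples from $x$ do not span a face. It vanishes on $|K|$. Let $\nu_K(N)$ be the number of points of $|K|$ with all coordinates in $\frac1N\mathbb Z$.

**Lemma 3.1.** *Let $m,N\ge1$ be integers, and put*
$$
\delta=4r^2\sqrt m\;\nu_K(N)^{2/m}/N .
$$
*The inclusion of $|K|$ in $\{x\in\Delta(V):U_r(x)\le\delta\}$ factors, up to homotopy, through a CW complex of dimension at most $m$.*

*Proof.* Write $U=U_r$, and let $A\subset|K|$ be the set of points counted by $\nu_K(N)$. For $p\in\Delta(A)$ define
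$$
x(p)=\sum_{a\in A}p_a\,a,\qquad \operatorname{Cov}(p)=\sum_{a\in A}p_a\,aa^{\mathsf T}-x(p)x(p)^{\mathsf T},\qquad H(p)=-\sum_{a\in A}p_a\log p_a .
$$
Then $0\le H(p)\le\log|A|$. Let $D(p)$ be the diagonal matrix with entries $x(p)_v+1/|V|$. It is positive definite and has trace $2$. With a further real variable $T$, put
$$
M=T\,D(p)-\operatorname{Cov}(p),\qquad g=r^2\sqrt m\,T-U(x(p)).
$$
Let $\Omega$ be the open set of pairs $(p,T)$ such that all $p_a>0$, $T>1/N$, $g>0$ and $M$ is positive definite. For small $\eta>0$ consider the function
$$
f=\frac m2\log T-H(p)-\eta\Big(\sum_a\log p_a+\log\det M+\log g+\log(T-1/N)\Big)
$$
on $\Omega$.

We have $p_a\le1$, $\det M\le(2T)^{|V|}$ and $g\le r^2\sqrt m\,T$. Hence
$$
f\ge\Big(\frac m2-\eta(|V|+2)\Big)\log T-\log|A|-O(\eta). \tag{1}
$$
For small $\eta$, the variable $T$ is therefore bounded on each sublevel set of $f$. On such a set the quantities $p_a$, $\det M$, $g$ and $T-1/N$ are then bounded away from zero. So the sublevel sets are compact.

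*Claim 1. At a critical point of $f$, the Hessian has at most $m$ non-positive eigenvalues.*

Put $\Lambda=\eta M^{-1}$ and $\beta=\eta/g$. The equation $\partial f/\partial T=0$ gives
$$
\operatorname{tr}(\Lambda D)+\beta r^2\sqrt m=\frac m{2T}-\frac{\eta}{T-1/N}<\frac m{2T}. \tag{2}
$$
Keep $T$ fixed and move $p$ along a line with direction $\xi$, where $\sum_a\xi_a=0$. Put $\|\xi\|^2=\sum_a\xi_a^2/p_a$ and $y=\sum_a\xi_a\,a$. Along this line $-H''=\|\xi\|^2$ and $M''=2yy^{\mathsf T}$. Moreover,
$$
(-\log\det M)''\ge-\operatorname{tr}(M^{-1}M''),\qquad(-\log g)''\ge-g''/g .
$$
Let $B$ be the Hessian matrix of the polynomial $U$ at $x(p)$. We obtain
$$
f''\ge\|\xi\|^2-2y^{\mathsf T}\Lambda y+\beta\,y^{\mathsf T}By. \tag{3}
$$

Take any $m$ such directions $\xi_1,\dots,\xi_m$ that are orthonormal for $\|\cdot\|$, and put $S=\sum_iy_iy_i^{\mathsf T}$. For $u\in\mathbb R^V$, the number $u\cdot y_i$ is the inner product in $L^2(p)$ of $\xi_i/p$ with the function $a\mapsto u\cdot(a-x(p))$. Bessel's inequality gives
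$$
S\preceq\operatorname{Cov}(p)\preceq TD .
$$
Thus $\operatorname{tr}(\Lambda S)\le T\operatorname{tr}(\Lambda D)$.

The matrix $D^{-1/2}SD^{-1/2}$ has rank at most $m$ and eigenvalues in $[0,T]$, so its Frobenius norm is at most $T\sqrt m$. The entries of $B$ lie in $[0,r(r-1)]$, so the Frobenius norm of $D^{1/2}BD^{1/2}$ is at most $r^2\operatorname{tr}D=2r^2$. Hence $|\operatorname{tr}(BS)|\le2r^2\sqrt m\,T$.

By (3), the sum of $f''$ over the $m$ directions is at least
$$
m-2T\big(\operatorname{tr}(\Lambda D)+\beta r^2\sqrt m\big),
$$
which is positive by (2). So the Hessian is not negative semidefinite on any $m$-dimensional subspace of the hyperplane $dT=0$. Every $(m+1)$-dimensional subspace contains such a subspace. This proves Claim 1.

For $x\in|K|$, let $p_x\in\Delta(A)$ be the law of the average of $N$ independent vertices sampled from $x$. It depends continuously on $x$, and
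$$
x(p_x)=x,\qquad\operatorname{Cov}(p_x)=\frac{\operatorname{diag}(x)-xx^{\mathsf T}}N\preceq\frac{D(p_x)}N .
$$
Let $p_x^t=(1-t)p_x+t\bar p$, where $\bar p$ is the uniform measure on $A$. By compactness there is $t_0>0$ such that $(p_x^t,2/N)\in\Omega$ and $U(x(p_x^t))\le\delta$ for all $x\in|K|$ and $0<t\le t_0$. Put $\iota(x)=(p_x^{t_0},2/N)$.

Now take $\eta$ so small that $f<\frac m2\log(3/N)$ on $\iota(|K|)$. By (1), we may also assume that $f\le\frac m2\log(3/N)$ implies $T\le4|A|^{2/m}/N$. Choose a regular value $c<\frac m2\log(3/N)$ such that $W=\{f\le c\}$ contains $\iota(|K|)$. Since $g>0$, the map $(p,T)\mapsto x(p)$ sends $W$ into $\{U\le\delta\}$. Its composition with $\iota$ is homotopic to the inclusion, by letting $t$ decrease to $0$.

Finally, $W$ is a compact manifold with boundary. A $C^2$-small perturbation in its interior turns $f$ into a Morse function, and by Claim 1 all its indices are at most $m$. Therefore $W$ is homotopy equivalent to a CW complex of dimension at most $m$ [9]. ∎

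Next we show that maps to an $s$-type extend to the region where $U_{s+2}$ is small. It is important that the threshold does not depend on $K$.

**Lemma 3.2.** *For every $s\ge1$ there is $\varepsilon_s>0$ with the following property. For every simplicial complex $K$, every map $\varphi$ from $|K|$ to an $s$-type $Y$ extends, up to homotopy, to $\{U_{s+2}\le\varepsilon_s\}$.*

*Proof.* Put $r=s+2$. Let $b$ be the number of chains of non-empty faces of an $(s+1)$-simplex, and put $\varepsilon=\varepsilon_s=\frac12(4b)^{-r}$. For a tuple $\tau$ of $j\le r$ vertices, let $u(\tau;x)$ be the probability that $\tau$, together with $r-j$ independent samples from $x$, does not span a face. Thus $u(\emptyset;x)=U_r(x)$. For $j<r$, the mean of $u(\tau,v;x)$ over a sample $v$ from $x$ equals $u(\tau;x)$.

Take an iterated derived subdivision of $\Delta(V)$ so fine that each function $u(\tau;\cdot)$ varies by at most $\varepsilon$ on each simplex. Let $L$ be the subcomplex generated by the simplices that meet $\{U_r\le\varepsilon\}$. It contains a subdivision of $K$, and $U_r\le2\varepsilon$ on $L$. Write $x_\sigma$ for the barycentre of a simplex $\sigma$.

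For each $\sigma\in L$ of dimension at most $s+1$, we choose a vertex $v_\sigma\in V$ in the support of $x_\sigma$ such that
$$
u(v_{\sigma_1},\dots,v_{\sigma_j};x_\sigma)\le(4b)^j\varepsilon\qquad\text{for every chain }\sigma_1<\dots<\sigma_j=\sigma. \tag{4}
$$
We do so by induction on $\dim\sigma$. For each such chain, the earlier choices give
$$
u(v_{\sigma_1},\dots,v_{\sigma_{j-1}};x_\sigma)\le2(4b)^{j-1}\varepsilon .
$$
By Markov's inequality, a sample $v_\sigma$ from $x_\sigma$ violates (4) for this chain with probability at most $1/(2b)$. There are at most $b$ chains, so a suitable $v_\sigma$ exists.

The right-hand side of (4) is less than $1$, so the vertices in (4) span a face of $K$. Hence $\sigma\mapsto v_\sigma$ defines a simplicial map $\psi$ from the derived subdivision of $\operatorname{skel}_{s+1}(L)$ to $K$. If $\sigma$ lies in a face of $K$, then so does $\psi(\sigma)$. Therefore $\psi$ is linearly homotopic to the inclusion on the $(s+1)$-skeleton of the subdivided $K$.

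Since $\pi_j(Y)=0$ for $j>s$, the map $\varphi\circ\psi$ extends over $L$. For the same reason, the homotopy between $\varphi\circ\psi$ and $\varphi$ extends over $|K|$. ∎

Together the two lemmas give the following.

**Theorem 3.3.** *For every $s\ge1$ there are constants $c_s,c_s'>0$ such that every $s$-essential simplicial complex $K$ of dimension $d\ge2$ satisfies*
$$
\nu_K(N)\ge\big(c_s'N/\sqrt d\,\big)^{(d-1)/2}\qquad\text{for all }N\ge1,
$$
*and has at least $(c_sd)^{d/4}$ facets.*

*Proof.* Apply Lemma 3.1 with $m=d-1$ and $r=s+2$. If $\delta\le\varepsilon_s$, then by Lemma 3.2 every map from $|K|$ to an $s$-type factors, up to homotopy, through a complex of dimension at most $d-1$. Hence $\delta>\varepsilon_s$. This gives the first inequality, with $c_s'=\varepsilon_s/(4r^2)$.

Now take $N=d$. A facet contains at most $\binom{2d}d\le4^d$ of the points counted by $\nu_K(d)$. So the number of facets is at least $4^{-d}(c_s'\sqrt d)^{(d-1)/2}$, which is at least $(c_sd)^{d/4}$ for a suitable $c_s$. ∎

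**Remark 3.4.** We have $\nu_K(N)\le|V|^N$. Taking $N$ to be a large constant times $\sqrt d$, we recover the bound $|V|\ge\exp(\Omega(\sqrt d))$ of [8].

## 4 Triangulations of iterated joins and products

In this section we triangulate the polytopes that will occur as cells of our decompositions.

**Definition 4.1.** We assign a *breadth* to polytopes built from points by joins and Cartesian products, up to affine isomorphism. A point has breadth $1$. If $P$ and $P'$ have breadths $w$ and $w'$, then $P\times P'$ has breadth $w+w'$, and the join $P*P'$ has breadth $\max(w,w')$.

By *random heights* we mean independent random variables with the Gumbel distribution function $\exp(-e^{-t})$. The next computation is a version of the Gumbel-max trick from statistics.

Let $P\subset\mathbb R^a$ be an $a$-dimensional polytope. For $y\in\mathbb R^a$, let $\pi_y(v)=e^{y\cdot v}/Z(y)$ be a probability measure on its vertices, where $Z(y)$ is the normalising sum. The *Fisher volume* of this family is
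$$
J(P)=\int_{\mathbb R^a}\sqrt{\det\operatorname{Cov}(\pi_y)}\,dy .
$$
It is invariant under affine isomorphisms, and it equals $1$ for a point. Let
$$
\mu_a=2^{a/2}\,\Gamma\!\left(\tfrac{a+1}2\right)/\sqrt\pi
$$
be the $a$-th absolute moment of a standard Gaussian variable.

**Lemma 4.2.** *The triangulation of $P$ induced by random heights has at most $\mu_aJ(P)$ facets in expectation.*

*Proof.* Let $S$ be a set of $a+1$ affinely independent vertices, and let $\det S$ be the determinant with rows $(1,v)$, $v\in S$. Write the heights on $S$ as $t-y\cdot v$. This change of variables has Jacobian $|\det S|$. The set $S$ is a facet exactly when every other vertex $v$ has height less than $t-y\cdot v$. The probability of this is
$$
|\det S|\iint e^{-(a+1)t}\exp\!\big(-e^{-t}Z(y)\big)\prod_{v\in S}e^{y\cdot v}\,dt\,dy=a!\,|\det S|\int\prod_{v\in S}\pi_y(v)\,dy .
$$
Summing over $S$, the expected number of facets is
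$$
\frac1{a+1}\int\mathbb E\,|\det(v_0,\dots,v_a)|\,dy,
$$
where the $v_i$ are independent samples from $\pi_y$ and the determinant again has rows $(1,v_i)$.

By the Cauchy–Binet formula, $\mathbb E\det(v_0,\dots,v_a)^2=(a+1)!\det\operatorname{Cov}(\pi_y)$. So the expectation is at most $\sqrt{a!/(a+1)}\,J(P)$. Finally, $a!/(a+1)\le\mu_a^2$ holds for $a=0,1$, and follows for all $a$ from $\mu_{a+2}=(a+1)\mu_a$. ∎

**Theorem 4.3.** *If $P$ has dimension $a$ and breadth $w$, then the triangulation induced by random heights has at most $(2\pi w)^{a/2}$ facets in expectation.*

*Proof.* By Lemma 4.2, it suffices to prove $\mu_aJ(P)\le(2\pi w)^{a/2}$. This holds for a point. Assume that it holds for $P$ and $P'$, of dimensions $a,a'$ and breadths $w,w'$.

Realise $P*P'$ with vertices $(v,0,0)$ and $(0,v',1)$. Under $\pi_{(y,y',t)}$, let $\lambda$ be the probability that the last coordinate is $1$. Taking the Schur complement of this coordinate, we find that the covariance matrix has determinant
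$$
\lambda(1-\lambda)\cdot(1-\lambda)^a\det\operatorname{Cov}(\pi_y)\cdot\lambda^{a'}\det\operatorname{Cov}(\pi_{y'}).
$$
For fixed $y,y'$ we have $d\lambda=\lambda(1-\lambda)\,dt$. Hence
$$
J(P*P')=J(P)J(P')\,\frac{\Gamma(\frac{a+1}2)\,\Gamma(\frac{a'+1}2)}{\Gamma(\frac{a+a'+2}2)} .
$$
Equivalently, $\mu_{a+a'+1}J(P*P')=\sqrt{2\pi}\cdot\mu_aJ(P)\cdot\mu_{a'}J(P')$. This proves the bound for the join.

For the product we have $J(P\times P')=J(P)J(P')$, and we may assume $a,a'\ge1$. Stirling's formula gives $\mu_a=\sqrt2\,(a/e)^{a/2}e^{-\vartheta/(12a)}$ with $0<\vartheta<1$. It follows that
$$
\frac{\mu_{a+a'}}{\mu_a\mu_{a'}}\le\frac{(a+a')^{(a+a')/2}}{a^{a/2}\,a'^{\,a'/2}}\le\frac{(w+w')^{(a+a')/2}}{w^{a/2}\,w'^{\,a'/2}},
$$
where the second step is the weighted inequality of arithmetic and geometric means. This proves the bound for the product. ∎

**Example 4.4.** A simplex has breadth $1$, so a product of $k$ simplices of dimension $k$ has breadth $k$. Its staircase subdivision has $(k^2)!/(k!)^k=k^{(1+o(1))k^2}$ facets. Random heights give at most $(2\pi k)^{k^2/2}$ in expectation.

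## 5 Polytopal decompositions of $\mathbb{CP}^n$

In this section we decompose $\mathbb{CP}^n$ into few polytopes of breadth about $\sqrt n$. We ask a short list of questions about a point of $\mathbb{CP}^n$, group the points according to the correct answers, and pass to the dual complex.

**Definition 5.1.** A *questionnaire* is a finite rooted tree whose levels consist alternately of *questions* and *answers*. The root is a question, and every question has at least one answer. The children of an answer are said to *follow* it.

A *record* is a set $R$ of answers such that a question has an answer in $R$ if and only if it is the root or follows a member of $R$. These questions are said to be *asked* in $R$. A record is *simple* if it contains exactly one answer to each asked question.

Let $\Pi$ be the polytope of non-negative weights on the answers such that the answers to each question have total weight equal to the weight of the answer it follows. For the root, the total is $1$. The supports of points of $\Pi$ are exactly the records. So the non-empty faces of $\Pi$ are the polytopes $\Pi(R)$ of weights supported in a record $R$, and its vertices correspond to the simple records.

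The face $\Pi(R)$ is built from points by taking a join over the answers to each question and a product over the questions following each answer. In particular, if no simple record asks more than $w$ questions, then every $\Pi(R)$ has breadth at most $w$.

For $z=[z_0:\dots:z_n]$ put
$$
\rho_j=\log\frac{|z_j|}{\max_l|z_l|}\in[-\infty,0],\qquad\theta_j=\frac{\arg z_j}{2\pi}\in\mathbb R/\mathbb Z .
$$
Only differences of the $\theta_j$ will be used. We call $j$ a *leader* if $\rho_j=0$. We also use an extra symbol $*$, with $\rho_*=0$.

Let $k=2^h$ be the least power of $2$ with $k^2\ge n+1$, and put $q=4h+6$. The *blocks* are the non-empty sets $\{0,\dots,n\}\cap[ik,(i+1)k)$. For $0\le t<h$, let $S(j,t)$ be the set of those $l\in\{0,\dots,n\}$ for which the highest binary digit where $l$ and $j$ differ is digit $t$. These sets partition the block of $j$, with $j$ removed. They are the sets used in prefix routing [10].

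We use two kinds of questions.

- $\operatorname{Pick}(S)$, for $S\subseteq\{0,\dots,n\}$, has the answers $l\in S\cup\{*\}$. It comes with constants $\gamma_l\in(0,\frac18)$ for $l\in S$, and $\gamma_*\in(-1,-\frac78)$. An answer $l$ is *correct* at $z$ if it maximises $\rho_l+\gamma_l$.
- $\operatorname{Phase}(j,l)$ comes with a constant $\gamma$. Its answers are the $q$ closed arcs $[\gamma+\frac iq,\gamma+\frac{i+1}q]$ of $\mathbb R/\mathbb Z$. An arc is *correct* at $z$ if $z_jz_l\neq0$ and the arc contains $\theta_l-\theta_j$.

We write $\operatorname{Link}(j,S)$ for a question $\operatorname{Pick}(S)$ in which each answer $l\ne*$ is followed by $\operatorname{Phase}(j,l)$.

The answers to the root of our questionnaire are the blocks, and a block is correct if it contains a leader. A block $B$ is followed by these questions.

1. The *leader question*. Its answers are the elements of $B$, and the leaders are the correct ones.
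2. For each $j\in B$, a question $\operatorname{Pick}(\{j\})$. Its answer $j$ is followed by $\operatorname{Link}(j,S(j,t))$ for all $0\le t<h$.
3. For each block $B'\ne B$, a question $\operatorname{Pick}(B)$. Each of its answers $j\ne*$ is followed by $\operatorname{Link}(j,B')$.

Every Pick and Phase question in the tree has its own constants. We choose all of these, together with $1$, to be linearly independent over $\mathbb Q$. A simple record asks at most
$$
w=2+k(2h+4)=O(\sqrt n\log n)
$$
questions.

A correct answer $l$ to a Pick question satisfies $\rho_l>-\frac98$. We shall also use the following immediate property.

(P) If $l\in S$ and $\rho_l\ge-\frac34$, then every correct answer $l'$ to $\operatorname{Pick}(S)$ lies in $S$ and satisfies $\rho_{l'}>\rho_l-\frac18$.

Let $R(z)$ be the set of those answers which are correct at $z$ and all of whose ancestor answers are correct at $z$. A question $\operatorname{Phase}(j,l)$ is reached only when $z_jz_l\ne0$, so $R(z)$ is a record. Put
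$$
\mathcal X_n=\{\Pi(R(z)):z\in\mathbb{CP}^n\}.
$$

We describe the ties at $z$ by two multigraphs. The graph $G_\rho(z)$ has vertex set $\{j:z_j\ne0\}\cup\{*\}$. It has an edge from $*$ to every leader and, for every Pick question in the tree, a path through its correct answers. The graph $G_\theta(z)$ has an edge $jl$ for every question $\operatorname{Phase}(j,l)$ with two correct answers.

**Lemma 5.2.** *The graphs $G_\rho(z)$ and $G_\theta(z)$ are forests, and $\mathcal X_n$ is a polytopal complex.*

*Proof.* The difference of $\rho$ along an edge of $G_\rho(z)$ is zero for a leader edge, and is a difference of two constants for a Pick edge. The leader edges form a star, so a cycle must use edges of some Pick question. These edges form a union of paths, and the constant at an end of such a path occurs exactly once in the sum around the cycle. This contradicts linear independence. Similarly, a cycle in $G_\theta(z)$ would make a non-empty signed sum of distinct constants rational.

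Now let $R'\subseteq R(z)$ be a record. In a forest, the differences along the edges can be changed independently by arbitrary small amounts. So we can perturb the non-zero coordinates of $z$, keeping $\rho_*=0$, in such a way that the leaders chosen in $R'$ keep $\rho_j=0$ and the other leaders get $\rho_j<0$. At the same time we can break the ties in each Pick and Phase question asked in $R'$ so that exactly its answers in $R'$ remain correct. A small perturbation creates no new correct answers. The perturbed point $z'$ therefore has $R(z')=R'$. Hence $\mathcal X_n$ is closed under taking faces. ∎

**Lemma 5.3.** *Let $R=R(z)$. Then $E(R)=\{z':R(z')\supseteq R\}$ is a closed ball, and the corresponding open ball is $\{z':R(z')=R\}$.*

*Proof.* Let $Q\subseteq\{0,\dots,n\}$ be the set of indices occurring as answers in $R$. Let $\Gamma$ be the graph on $Q$ with an edge $jl$ for each question $\operatorname{Phase}(j,l)$ asked in $R$. Fix a leader $\ell$ of $z$.

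*Claim 2. Every vertex of $\Gamma$ has distance at most $2h+2$ from $\ell$.*

Let $B$ be a block in $R$. Call $j\in B$ *active* if $R$ contains the answer $j$ to the question $\operatorname{Pick}(\{j\})$ of item 2. By (P), this is the case whenever $\rho_j\ge-\frac34$.

Suppose that $j\in B$ is active, and that $l\in B\setminus\{j\}$ has $\rho_l\ge-\frac12$. Then $l\in S(j,t)$ for some $t$. By (P), the question $\operatorname{Link}(j,S(j,t))$ joins $j$ to some $j'\in S(j,t)$ with $\rho_{j'}>-\frac58$. This $j'$ is active, and it agrees with $l$ in digit $t$ and in all higher digits. Repeating the step, we reach $l$ along at most $h$ edges.

Every element of $Q$ is equal or adjacent to an active element of some block $B\in R$. If $\ell\in B$, we are done. Otherwise let $B'$ be the block of $\ell$, which also lies in $R$. By (P), item 3 gives an edge $jl$ with $j\in B$, $l\in B'$ and $\rho_j,\rho_l>-\frac18$. We go to $j$ within $B$, cross this edge, and go on to $\ell$ within $B'$. The total length is at most $1+h+1+h$. This proves Claim 2.

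All points of $E(R)$ have $\ell$ as a leader, so we normalise their $\ell$-th coordinate to be $1$. The conditions defining $E(R)$ are of three types.

First, there are linear conditions on $(\rho_j)_{j\in Q}$. They imply $-\frac98\le\rho_j\le0$, so they define a convex polytope $P_1$.

Second, an index $j\notin Q$ occurs only on the smaller side of inequalities whose other side is a constant or involves an index in $Q$. So the $j$-th coordinate ranges over a closed disc about $0$, whose radius is a positive continuous function on $P_1$.

Third, there are conditions on $(\theta_j)_{j\in Q}$. By Claim 2, $\Gamma$ has a spanning tree with root $\ell$ and depth at most $2h+2$. For each tree edge, choose one of the arcs that $R$ prescribes for it and lift this arc to an interval in $\mathbb R$. These conditions define a parallelepiped in $\mathbb R^{Q\setminus\{\ell\}}$ that embeds in the torus of arguments. On it, any difference $\theta_l-\theta_j$ ranges over an interval of length at most $(4h+4)/q<1-1/q$. Such an interval meets at most one lift of any arc of length $1/q$. So each remaining arc in $R$ imposes two linear inequalities, and we obtain a convex polytope $P_2$.

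Thus $E(R)$ is homeomorphic to the product of $P_1$, $P_2$ and $n+1-|Q|$ closed discs. Since $R=R(z)$, every defining inequality that is tight at $z$ is an equality throughout $E(R)$. A point $z'\in E(R)$ has $R(z')=R$ exactly when all the other inequalities are strict at $z'$. These points form the product of the relative interiors. ∎

**Theorem 5.4.** *The polytopal complex $\mathcal X_n$ is homeomorphic to $\mathbb{CP}^n$. It has $(\log n)^{O(n)}$ facets, each of breadth $O(\sqrt n\log n)$.*

*Proof.* By Lemma 5.3, the sets $E(R)$ are closed balls whose open balls partition $\mathbb{CP}^n$. The boundary of $E(R)$ is the union of the $E(R')$ with $R'\supsetneq R$. So these balls form a regular CW complex whose poset is opposite to that of $\mathcal X_n$. This proves the first assertion. The breadth is at most $w$.

Facets of $\mathcal X_n$ correspond to the cells $E(R)$ that consist of a single point $z$. For such a cell there is no disc factor, so all $z_j\ne0$. To count these points, we treat the set of leaders, together with $*$, as the set of correct answers to one additional Pick question whose constants are all zero.

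*Claim 3. Fix a family of $N$ Pick questions. At a point with no zero coordinate, these questions have at most $N+n+1$ correct answers in total. Over all such points, the number of lists $(A_1,\dots,A_N)$ of their sets of correct answers is at most*
$$
\binom{N+n+1}{n+1}\binom{N+2n+3}{n+2}.
$$

The first statement holds because the forest $G_\rho(z)$ has at most $n+1$ edges. For the second, we show that a list is determined by the numbers $a_i=|A_i|$ and $b_l=|\{i:l\in A_i\}|$. (Compare the degree vectors in [11, Section 12].) Suppose that lists $(A_i)$ at $\rho$ and $(A_i')$ at $\rho'$ give the same numbers. Write $\gamma_{il}$ for the constants of the $i$-th question. Then
$$
\sum_i\sum_{l\in A_i}(\rho_l+\gamma_{il})\ge\sum_i\sum_{l\in A_i'}(\rho_l+\gamma_{il}),
$$
with equality only if the lists agree. The terms $\rho_l$ cancel. The same argument at $\rho'$ gives the reverse inequality, so the lists agree. Finally, the numbers $a_i-1$ have sum at most $n+1$, and the $n+2$ numbers $b_l$ have sum at most $N+n+1$. This proves Claim 3.

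Apply Claim 3 first to the family of all Pick questions, including the additional one, except those inside the Links of item 3. This family has at most $(n+1)(h+1)+k^2+1=O(n\log n)$ members, so it has $(\log n)^{O(n)}$ lists.

Once such a list is fixed, at most $k^2+n+1$ of the Links of item 3 follow a correct answer. By Claim 3 again, their Pick questions have $e^{O(n)}$ lists. The two lists determine $R$, except for the answers to Phase questions. The number of asked Phase questions is at most the number of correct answers in the two lists, which is $O(n\log n)$.

Since $P_2$ is a point, the asked Phase questions with two correct answers connect all $n+1$ indices. So the arguments of $z$ are determined by choosing $n$ asked Phase questions and one of the $q$ arc endpoints for each. There are at most $\binom{O(qn\log n)}{n}=(\log n)^{O(n)}$ choices. This completes the count. ∎

## 6 Triangulations of $\mathbb{CP}^n$ and $\mathbb{RP}^d$

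We now combine the results of the last three sections.

**Theorem 6.1.** *There are constants $c,C>0$ such that, for all sufficiently large $n$,*
$$
(cn)^{n/2}\le F(\mathbb{CP}^n)\le n^{n/2}(\log n)^{Cn}.
$$
*In particular, $F(\mathbb{CP}^n)=n^{n/2+o(n)}$. The upper bound is achieved by a triangulation with $\exp(O(\sqrt n\log^2n))$ vertices.*

*Proof.* The lower bound is Theorem 3.3 with $s=2$ and $d=2n$.

For the upper bound, give random heights to the vertices of $\mathcal X_n$. By Theorem 5.4, this yields a triangulation of $\mathbb{CP}^n$ almost surely. The facets of $\mathcal X_n$ have dimension $2n$. By Theorems 4.3 and 5.4, the expected number of facets of the triangulation is at most
$$
(\log n)^{O(n)}(2\pi w)^n=n^{n/2}(\log n)^{O(n)} .
$$
Some choice of heights does at least as well. The vertices are simple records, and there are at most $\max(k+1,q)^w$ of these. ∎

In the real case no Phase questions are needed, and the logarithms disappear.

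**Theorem 6.2.** *There are constants $c,C>0$ such that, for all $d\ge2$,*
$$
(cd)^{d/4}\le F(\mathbb{RP}^d)\le(Cd)^{d/4}.
$$

*Proof.* The lower bound is Theorem 3.3 with $s=1$.

For the upper bound we work on the sphere $\{z\in\mathbb R^{d+1}:\max_j|z_j|=1\}$, with blocks and root question as in Section 5 for $n=d$. In leader and Pick questions, replace each answer $l\ne*$ by two answers $(l,+)$ and $(l,-)$. Such an answer is correct if $l$ is correct in the earlier sense and $z_l$ has the indicated sign. A block $B$ is now followed by the leader question, by $\operatorname{Pick}(\{j\})$ for each $j\in B$, and by $\operatorname{Pick}(B')$ for each block $B'\ne B$. There are no further questions.

The proof of Lemma 5.2 applies unchanged. A record fixes the signs of all coordinates in $Q$. So, as in Lemma 5.3, the cell $E(R)$ is the product of the polytope $P_1$ with closed intervals. We obtain a polytopal $d$-sphere $\mathcal Y$, whose faces have breadth $O(\sqrt d)$. There are only $O(d)$ Pick questions. A facet of $\mathcal Y$ is determined by a list as in Claim 3 and by $d+1$ signs, so $\mathcal Y$ has $e^{O(d)}$ facets.

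Reversing all signs is a linear involution of $\mathcal Y$. It corresponds to the antipodal map, which permutes the cells $E(R)$ freely. The homeomorphism between $\mathcal Y$ and the sphere can therefore be constructed equivariantly, one pair of cells at a time.

*Claim 4. If $v$ and $v'$ are vertices of $\mathcal Y$, then $v$ cannot share a face with $v'$ and also share a face with $-v'$.*

Let $B$ and $B'$ be the blocks in the simple records $v$ and $v'$, and suppose that $v,v'\subseteq R(z)$. Consider the answer of $v'$ to the leader question if $B'=B$, and its answer to $\operatorname{Pick}(B)$ otherwise. Since $B$ contains a leader of $z$, property (P) shows that this answer is a pair $(l,\epsilon)$ with $l\in B$ and $\rho_l>-\frac18$. By (P) again, $v$ gives the answer $(l,\epsilon)$ to $\operatorname{Pick}(\{l\})$. If $v$ also shared a face with $-v'$, the same argument would show that this answer is $(l,-\epsilon)$. This proves Claim 4.

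Taking $v'=v$, we see that no face contains two antipodal vertices. Choose one random height for each antipodal pair of vertices, and give it to both members. The heights on each face are then independent. By Theorem 4.3, some choice gives an invariant triangulation of $\mathcal Y$ with at most $e^{O(d)}\cdot O(\sqrt d)^{d/2}\le(Cd)^{d/4}$ facets.

By Claim 4, antipodal vertices are at distance at least $3$ in its edge graph. Hence the quotient is a simplicial complex, and it triangulates $\mathbb{RP}^d$. ∎

Theorem 3.3 and Example 2.2 also have the following consequence.

**Corollary 6.3.** *There is an absolute constant $c>0$ such that $F(M)\ge(cd)^{d/4}$ whenever the closed triangulable $d$-manifold $M$, $d\ge2$, is essential, symplectic, or a quaternionic projective space. The exponent $d/4$ is optimal for the class of essential manifolds and for the class of symplectic manifolds.*

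The optimality follows from Theorems 6.2 and 6.1, respectively.

**Remark 6.4.** Theorem 3.3 fails for simplicial cell complexes, since $\mathbb{RP}^d$ has such a decomposition with $2^d$ facets. For $\mathbb{CP}^n$, Theorem 6.1 improves the upper bound of [6] in this larger class too, but we do not know whether the lower bound extends to it.

It does extend when the generator of $H^2(\mathbb{CP}^n;\mathbb Z)$ is represented by a real cocycle whose values have absolute value at most a constant $\kappa$. Indeed, the associated Whitney form $\omega$ [13] has constant coefficients of size at most $2\kappa$ on each standard $2n$-simplex. By Hadamard's inequality its Pfaffian has absolute value at most $(2\kappa\sqrt{2n})^n$. So each facet contributes at most $n!\,(2\kappa\sqrt{2n})^n/(2n)!$ to $\int\omega^n=1$, and there are at least $(\sqrt n/(3\kappa))^n$ facets.
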